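# Universality of ground-state correlations in fully frustrated 2D Ising models on periodic graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-distance behaviour of all spin correlations of the fully frustrated Ising model at zero temperature. The graph is any doubly periodic planar graph with bipartite dual, and the ground states are assumed to be liquid, with a spectral curve meeting the unit torus at two distinct points. No isoradiality is required, and the curve may have any genus. We prove that the correlations are asymptotically those of a massless free field, up to periodically modulated amplitudes, and that the amplitudes never vanish under a non-degeneracy condition. In particular, the exponent 1/2 found by Stephenson on the triangular lattice is universal. We also prove that the staggered magnetization converges in law to a conformally covariant field, whose real part has the correlations of the product of two critical Ising models.

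## 1 Introduction

Let $G=(V,E)$ be a planar graph, periodic under a lattice $\Lambda\simeq\mathbb Z^2$. Its edges carry periodic coupling constants $\varepsilon_e\mathsf J_e$, with $\varepsilon_e=\pm1$ and $\mathsf J_e>0$. In a spin configuration $\sigma\in\{\pm1\}^V$, the edge $e=xy$ is *unsatisfied* if $\varepsilon_e\sigma_x\sigma_y=-1$. The Ising weight of $\sigma$ is the product of $e^{-2\mathsf J_e}$ over its unsatisfied edges. The model is *fully frustrated* if the product of the signs around every face is $-1$. Every face then has an odd number of unsatisfied edges.

Write $\mathsf J_e=\beta-\frac12\log\nu_e$ and let $\beta\to\infty$. The surviving configurations have exactly one unsatisfied edge per face. These edges form a dimer configuration of the dual graph $G^*$, weighted by $\nu$. When $G^*$ is bipartite, this dimer model has a canonical infinite-volume Gibbs measure [KOS06]. It determines the spins up to a global sign, which we choose uniformly. We call the result the *zero-temperature Ising model*, and write $\langle\,\cdot\,\rangle$ for its expectation. Thus the temperature is sent to zero before the volume is sent to infinity.

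**Historical perspective: critical ground states.** Wannier [Wan50] found that the triangular antiferromagnet has positive entropy at zero temperature. Stephenson [Ste64, Ste70] showed that its correlations along a lattice axis decay as $r^{-1/2}$, with an oscillation of period three. Forgacs [For80] obtained the same exponent for Villain's fully frustrated square lattice [Vil77], and proposed that it is universal. Nienhuis, Hilhorst and Blöte [NHB84] gave the heuristic explanation: the spin is the parity of a height function, which should behave as a Gaussian free field.

Kenyon, Okounkov and Sheffield [KOS06] proved that the height variance grows logarithmically in the liquid phase of any periodic bipartite graph. This does not give the spin correlations, which are values of the characteristic function of the height at the point $\pi$, where two Gaussian contributions interfere. Such *electric correlators* were studied by Pinson [Pin04] on the square lattice. The closest earlier work is that of Dubédat [Dub11, Dub15], who treats isoradial graphs with critical weights, where the spectral curve has genus 0.

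On a general periodic graph, the two-point function along an axis is a block Toeplitz determinant whose symbol has two jumps. The theorem of Basor, Ehrhardt and Virtanen [BEV25] on such determinants excludes the jumps that occur here, which have eigenvalue $-1$. For scalar symbols this borderline case was settled by Deift, Its and Krasovsky [DIK11].

Recently, de Tilière and Rey [dTR26] classified the Ising models on isoradial graphs whose spectral curve has genus 1. Their Family III is fully frustrated, requires $G^*$ to be bipartite, and degenerates at zero temperature. In their third open question, they relate it to Stephenson's $r^{-1/2}$ decay and ask which model it corresponds to.

**Main contributions.** We identify the zero-temperature limit for general periodic graphs with bipartite dual. We use two conditions, stated precisely in Section 2. Condition (L) says that the dimer model is liquid and that the two zeros of its characteristic polynomial on the unit torus are distinct. Condition (N) says that the corresponding null vectors of the Kasteleyn matrix have no zero entry.

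A vector $\mathbf q\in\{\pm1\}^n$ is *neutral* if $\sum_jq_j=0$. For a complex number $A$, set $A^{(+1)}=A$ and $A^{(-1)}=\bar A$.

**Theorem 1.1.** *Suppose that $G^*$ is bipartite and that (L) holds. There exist a linear identification of the plane with $\mathbb C$, a unitary character $\chi$ of $\Lambda$ with $\chi^2\not\equiv1$, and amplitudes $(A_x)_{x\in V}$ with $A_{x+u}=\chi(u)A_x$ for $u\in\Lambda$, such that the following holds. For every even $n$ and every $\kappa>0$,*

$$
\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle=\sum_{\mathbf q\ \mathrm{neutral}}\ \prod_{j=1}^nA_{x_j}^{(q_j)}\prod_{i<j}|x_i-x_j|^{q_iq_j/2}+o(r^{-n/4})\tag{1.1}
$$

*as $r\to\infty$, uniformly over sites with $\kappa r\le|x_i-x_j|\le r/\kappa$ for all $i\ne j$. If (N) also holds, then $A_x\neq0$ for every site $x$.*

In particular,

$$
\langle\sigma_x\sigma_y\rangle=\frac{2\operatorname{Re}(A_x\overline{A_y})+o(1)}{|x-y|^{1/2}}\qquad\text{as }|x-y|\to\infty .
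$$

The graph and the weights enter only through the complex coordinate and the amplitudes.

Our second result describes the limiting field. Let $V_1$ be the set of sites of a fundamental domain, and let $\mathcal A$ be its area. For a real, continuous, compactly supported function $f$, define the *staggered magnetization*

$$
\Phi_r(f)=\frac{\mathcal A}{\sum_{x\in V_1}|A_x|^2}\;r^{-7/4}\sum_{x\in V}f(x/r)\,\overline{A_x}\,\sigma_x .
$$

**Theorem 1.2.** *Suppose that (L) and (N) hold. The finite-dimensional distributions of $\Phi_r$ converge to those of a complex field $\Phi$. It is characterized by*

$$
\mathbb E\prod_{j=1}^n\Phi(f_j)^{(q_j)}=\mathbf 1_{\{\mathbf q\ \mathrm{neutral}\}}\int_{\mathbb C^n}\prod_jf_j(z_j)\prod_{i<j}|z_i-z_j|^{q_iq_j/2}\,d^2z_1\cdots d^2z_n .\tag{1.2}
$$

These correlation functions are Möbius covariant, with scaling dimension $1/4$. The field $\Phi$ is the imaginary multiplicative chaos $:\!e^{i\phi/\sqrt2}\!:$ of the whole-plane free field $\phi$ [JSW20]. Its law is invariant under multiplication by a phase, although the lattice model has only the spin-flip symmetry. By the bosonization identities [Dub11, CHI15], the correlations of $\sqrt2\operatorname{Re}\Phi$ are the squares of the critical Ising spin correlations. This answers the question of [dTR26] at zero temperature (see Section 5).

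Following Dubédat [Dub15], we view a spin as a vortex of flux $\pi$ for the Kasteleyn matrix, and compute variations of determinants with an approximate inverse. We depart from his approach by first spreading each vortex over a disc of radius $D$. The approximate inverse is then accurate uniformly in the positions, even at flux $\pi$, and no exact discrete complex analysis is needed. Shrinking the discs back to points is a perturbation of finite rank, which produces the sum over $\mathbf q$. The non-vanishing of $A_x$ comes from a maximum principle on a double cover. It is a form of the principle behind T-graphs and t-embeddings [KS04, CLR23].

Several questions remain open here.

1. We do not treat the exceptional liquid weights for which the two zeros merge into a real node.
2. Our results hold in the whole plane. Bounded domains would require control of the boundary heights.
3. We say nothing about the geometry of spin clusters.

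**Outline of the paper.** Section 2 contains the background. Section 3 studies smeared vortices: we invert their Kasteleyn matrix and prove a Gaussian formula for their correlations. Section 4 proves Theorems 1.1 and 1.2. Section 5 gives examples.

## 2 Background

### 2.1 The dimer model

Set $\Gamma=G^*$. We assume that $\Gamma$ is simple, that its faces are bounded by simple cycles, and that it has a periodic bipartite colouring $B\sqcup W$ and a periodic dimer configuration $\mathsf M_0$.

We draw $\Gamma$ periodically with piecewise smooth edges, each site $x\in V$ lying inside the corresponding face. Vertices are identified with their positions. Each edge $e=wb$ is oriented from white to black, and $z_e=b-w$. The set $E_1$ consists of the edges of a fundamental domain.

The Kasteleyn matrix is $K(w,b)=\pm\nu_{wb}$. The signs are periodic, and their product around a face of degree $2\ell$ is $(-1)^{\ell+1}$. Let $\hat K(k)$ be the action of $K$ on functions satisfying $f(\cdot+u)=e^{ik\cdot u}f$ for $u\in\Lambda$, written in a fundamental domain. Set $P(k)=\det\hat K(k)$, and let $K^{-1}$ be the inverse Fourier transform of $\hat K^{-1}$. The Gibbs measure of [KOS06] is given by

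$$
\mathbb P(w_1b_1,\dots,w_\ell b_\ell\in\mathsf M)=\prod_iK(w_i,b_i)\,\det\big(K^{-1}(b_i,w_j)\big)_{i,j}.\tag{2.1}
$$

We write $\mathbb P(e)$ for the probability that $e\in\mathsf M$.

**Condition (L).** *On the dual torus, $P$ has exactly two zeros $k_0\neq-k_0$, and its differential at $k_0$ is an invertible real-linear map $\mathbb R^2\to\mathbb C$.*

Since the spectral curve is a Harnack curve [KOS06], this holds in the whole liquid phase, except when the two zeros merge.

Set $\lambda(u)=e^{ik_0\cdot u}$, so that $\lambda^2\not\equiv1$. Under (L), the matrix $\hat K(k_0)$ has corank one. Hence there are non-zero functions $\mathsf f$ on $B$ and $\mathsf g$ on $W$, unique up to scalars, such that

$$
K\mathsf f=0,\qquad \mathsf gK=0,\qquad \mathsf f(\cdot+u)=\lambda(u)\mathsf f,\qquad \mathsf g(\cdot+u)=\overline{\lambda(u)}\,\mathsf g .
$$

**Condition (N).** *The functions $\mathsf f$ and $\mathsf g$ vanish nowhere.*

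Some condition of this kind is needed for non-vanishing. Suppose that the boundary of a face $x$ is always matched within itself, in two ways of equal weight. Then $\sigma_x$ is independent of the other spins, and $A_x=0$.

### 2.2 Spins and heights

The height function $h$ on $V$ is defined, up to a constant, by

$$
h(\text{left of }e)-h(\text{right of }e)=\mathbf 1_{e\in\mathsf M}-\mathbf 1_{e\in\mathsf M_0}.
$$

We fix it to be $0$ at one site, and set $\bar h=\mathbb Eh$.

Two periodic, fully frustrated choices of signs differ by a change of variables $\sigma_x\mapsto\xi_x\sigma_x$, where $\xi$ is periodic up to a $\pm1$-valued character. This can be absorbed in $A_x$ and $\chi$. We may therefore assume that $\varepsilon_e=-1$ exactly on $\mathsf M_0$. Then, for every neutral $\mathbf q$,

$$
\sigma_{x_1}\cdots\sigma_{x_n}=\exp\Big(i\pi\sum_jq_jh(x_j)\Big).\tag{2.2}
$$

Define $\chi(u)=\exp\big(i\pi(\bar h(x+u)-\bar h(x))\big)$, which does not depend on $x$.

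### 2.3 The liquid phase

Set $\omega_e=\mathsf g(w)K(w,b)\mathsf f(b)$. This is a periodic, divergence-free flow. The differential of $P$ at $k_0$ is a non-zero multiple of $k\mapsto\sum_{E_1}\omega_e\,(k\cdot z_e)$. By (L), we can choose a complex linear coordinate on the plane, and normalize $\mathsf f$, so that

$$
\sum_{e\in E_1}\omega_ez_e=0,\qquad\sum_{e\in E_1}\omega_e\bar z_e=\mathcal A .\tag{2.3}
$$

This is the coordinate of Theorem 1.1. We use it to orient the plane.

**Lemma 2.1.**

1. *There is a function $\mathsf f_1$ on $B$, with $\mathsf f_1(\cdot+u)=\lambda(u)\mathsf f_1$, such that for every $w$*
$$\sum_bK(w,b)\big[(b-w)\mathsf f(b)+\mathsf f_1(b)\big]=0.\tag{2.4}$$
2. *We have $K^{-1}(b,w)=2\operatorname{Re}\dfrac{\mathsf f(b)\mathsf g(w)}{\pi(b-w)}+O(|b-w|^{-2})$.*
3. *If $Kf=0$ and $f$ tends to $0$ at infinity, then $f=0$.*
4. *We have $\chi^2=\lambda^2$.*

*Proof.* By the first identity of (2.3), the function $w\mapsto\sum_bK(w,b)(b-w)\mathsf f(b)$ is annihilated by $\mathsf g$ on a fundamental domain. It therefore lies in the range of $\hat K(k_0)$, which proves Point 1.

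Point 2 is the asymptotic formula of [KOS06, Section 4]. To identify the constant, note that by (2.3) the vanishing part of $\hat K(k_0+k)$ is $\frac{i\mathcal A}{2}k+O(|k|^2)$, with $k$ viewed as a complex number. This is $\mathcal A$ times the symbol of $\bar\partial$, whose fundamental solution is $1/(\pi z)$.

In Point 3, the Fourier transform of $f$ is supported on $\{\pm k_0\}$. So $f$ is an exponential polynomial on each $\Lambda$-orbit, and it cannot tend to $0$ unless it vanishes.

For Point 4, let $(u_1,u_2)$ be any positively oriented basis of $\Lambda$, and put $k_j=k\cdot u_j$. Let $n_2(e)$ be the $u_2$-coordinate of the translation between the fundamental domains of the two ends of $e$. Then

$$\bar h(x+u_1)-\bar h(x)\equiv-\sum_{E_1}n_2(e)\mathbb P(e)\pmod 1 .$$

By (2.1), the last sum is the average over $k_1$ of the winding number of $k_2\mapsto P(k)$. By (2.3), $P$ preserves orientation at $k_0$ and reverses it at $-k_0$. The winding number thus jumps by $+1$ at $k_1=k_0\cdot u_1$, and by $-1$ at $k_1=-k_0\cdot u_1$. Its average is $-k_0\cdot u_1/\pi$ modulo $1$, so $\chi(u_1)^2=\lambda(u_1)^2$. ∎

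### 2.4 Fredholm determinants

Let $d:W\to[1,\infty)$ satisfy $\sum_wd(w)^{-3}<\infty$. We call a kernel $T$ *dominated* if

$$|T(w',w)|\le C\,d(w')^{-5/2}d(w)^{-1/2}.$$

The determinant $\det(I+T)$ is then defined as the sum of the principal minors of $T$. By Hadamard's inequality, the minors of order $\ell$ contribute at most $\ell^{\ell/2}(C\sum d^{-3})^\ell/\ell!$ in absolute value.

We use two classical consequences. The determinant is multiplicative. Also, for bounded $C$ and $\sum d^{-3}$, restricting $T$ to a subset of $W$ changes the determinant by an amount that tends to $0$ with the omitted part of $\sum d^{-3}$.

## 3 Smeared vortices

### 3.1 Connections

A *connection* is a real function $a$ on the oriented edges of $\Gamma$. Set $K_a(w,b)=K(w,b)e^{ia(wb)}$, and let $m_a(x)$ be the counterclockwise circulation of $a$ around the face $x$. If $m_a$ has finite support and zero sum, define

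$$
\tau(a)=\mathbb E\exp\Big(i\sum_xm_a(x)\big(h(x)-\bar h(x)\big)\Big).
$$

**Lemma 3.1.** *Suppose that $\tau(a)$ is defined, and that $K_a$ has a right inverse $K_a^{-1}$ whose columns tend to $0$ at infinity. Then $\tau(a)\ne0$, and for every finitely supported connection $c$,*

$$
\frac{\tau(a+c)}{\tau(a)}=e^{-i\sum_ec(e)\mathbb P(e)}\det\big(I+(K_{a+c}-K_a)K_a^{-1}\big).
$$

*Proof.* Adding a gradient to $a$ conjugates $K_a$ by a diagonal unitary matrix and does not change $m_a$. We may thus assume that $a$ has finite support. Summation by parts and (2.1) give

$$\tau(a)=e^{-i\sum a(e)\mathbb P(e)}\det\big(I+(K_a-K)K^{-1}\big).$$

Put $U=K_a-K$ and $U'=K_{a+c}-K$. Lemma 2.1(3) gives $K_a^{-1}=K^{-1}(I-UK_a^{-1})$. Hence

$$(I+U'K^{-1})(I-UK_a^{-1})=I+(U'-U)K_a^{-1}.$$

All three matrices differ from the identity in finitely many rows. Take determinants, first with $c=0$ and then with general $c$. ∎

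### 3.2 Definition and first properties

Fix a smooth radial function $\varphi_1$, equal to $\log|z|$ for $|z|\ge1$. Set $\varphi_D(z)=\log D+\varphi_1(z/D)$.

A *system of vortices* consists of sites $x_1,\dots,x_n$, not necessarily distinct, and charges $q_j=\pm1$. We require that $\mathbf q$ is neutral, or that $n=1$. For $t>0$, the *blocks at scale $t$* are the connected components of the graph joining $i$ to $j$ when $|x_i-x_j|\le t$.

**Definition 3.2.** A system is *$M$-balanced* if the set of scales $t$ at which some block has total charge outside $\{0,\pm1\}$ has measure at most $M$ for $dt/t$.

Sites at mutual distances in $[\kappa r,r/\kappa]$ form a $2\log(1/\kappa)$-balanced system for every neutral $\mathbf q$. Moreover, any $n$ sites, with $n$ even, can be given charges that make them $0$-balanced. Indeed, blocks are nested, so we can number the sites so that every block is an interval, and take $q_j=(-1)^j$.

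In the rest of this section we fix an $M$-balanced system. Constants depend only on the model, $n$ and $M$, unless stated otherwise, and $D$ is larger than such a constant. Set

$$
\varphi(z)=\tfrac12\sum_jq_j\varphi_D(z-x_j),\qquad d(z)=D+\min_j|z-x_j|,\qquad\delta=\frac{\log D}{D}.
$$

Let $a$ be the real 1-form defined by $ia=\partial\varphi\,dz-\bar\partial\varphi\,d\bar z$. We also write $a$ for the connection obtained by integrating it along edges. Its curvature $\Delta\varphi$ is supported in the discs of radius $D$ around the $x_j$, and the $j$-th vortex has total flux $\pi q_j$.

**Lemma 3.3.** *We have $\sum_wd(w)^{-3}\le C/D$, and the derivatives of $\varphi$ of order $\ell\in\{1,\dots,4\}$ are bounded by $Cd^{-\ell}$. Moreover,*

$$
e^{|\varphi(z)-\varphi(z')|}\le C\,\frac{d(z)+|z-z'|}{\sqrt{d(z)d(z')}}.\tag{3.1}
$$

*Proof.* Only (3.1) needs an argument. Let $Q(z,t)$ be the total charge of the vortices within distance $t$ of $z$. Since $\varphi_D(z)=\log\max(D,|z|)+O(1)$,

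$$\varphi(z)-\varphi(z')=-\frac12\int_D^\infty\big(Q(z,t)-Q(z',t)\big)\frac{dt}t+O(1).$$

Call $t$ *good* if no distance between two of the points $z,z',x_1,\dots,x_n$ lies in $(t/2,t]$. The other scales have bounded measure for $dt/t$.

At a good scale, being within distance $t$ is an equivalence relation on these points. The vortices counted by $Q(z,t)$ then form a block, or the empty set. Hence $|Q(z,t)|\le1$ outside a set of scales of bounded measure, and the same holds for $z'$. At a good scale $t\ge|z-z'|$ we also have $Q(z,t)=Q(z',t)$. Finally, $Q(z,t)=0$ for $t<\min_j|z-x_j|$. Therefore

$$|\varphi(z)-\varphi(z')|\le\tfrac12\log^+\frac{|z-z'|}{d(z)}+\tfrac12\log^+\frac{|z-z'|}{d(z')}+C .$$

This gives (3.1), because $d(z')\le d(z)+|z-z'|$. ∎

### 3.3 The inverse Kasteleyn matrix

Write $a=a_z\,dz+a_{\bar z}\,d\bar z$. The covariant derivatives are

$$\nabla=\partial+ia_z=\partial+\partial\varphi,\qquad\bar\nabla=\bar\partial+ia_{\bar z}=\bar\partial-\bar\partial\varphi .$$

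Thus $\bar\nabla(e^\varphi F)=0$ when $F$ is holomorphic. We lift a smooth function $\phi$ to the black vertices by

$$L\phi=\mathsf f\phi+\mathsf f_1\nabla\phi,$$

and we write $L_0$ for this lift when $\varphi=0$.

Let $F$ be holomorphic near a white vertex $w'$. Expand $K_aL(e^\varphi F)(w')$ by Taylor's formula. The term of order zero vanishes because $K\mathsf f=0$. The term of order one vanishes by (2.4) and $\bar\nabla(e^\varphi F)=0$. Hence

$$
|K_aL(e^\varphi F)(w')|\le Ce^{\varphi(w')}\sup\Big(|F''|+\frac{|F'|}{d}+\frac{|F|}{d^2}\Big),\tag{3.2}
$$

where the supremum is over a ball of bounded radius around $w'$.

The *mirror* of an expression is obtained by replacing $\varphi$ with $-\varphi$ and taking the complex conjugate. The matrix $K_a$ is its own mirror. Set

$$
\phi_w(z)=\frac{e^{\varphi(z)-\varphi(w)}}{\pi(z-w)},\qquad\theta_w(z)=\int_{[w,z]}a,\qquad\mathcal E(b,w)=K^{-1}(b,w)-2\operatorname{Re}\Big[\mathsf g(w)L_0\tfrac1{\pi(\cdot-w)}(b)\Big].
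$$

By Lemma 2.1(2), $\mathcal E(b,w)=O(|b-w|^{-2})$. Let $\zeta$ be a smooth function equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$. Our approximate inverse is

$$
S(b,w)=\big\{\mathsf g(w)L\phi_w(b)+\text{mirror}\big\}+\zeta\Big(\frac{|b-w|}{d(w)}\Big)e^{-i\theta_w(b)}\mathcal E(b,w).\tag{3.3}
$$

Put $R=K_aS-I$, and

$$N(p,p')=\frac{\mathbf 1_{\{|p-p'|\le d(p')/3\}}}{1+|p-p'|}+\frac1{\sqrt{d(p)d(p')}} .$$

**Proposition 3.4.** *We have $|S|\le CN$ and $|R(w',w)|\le Cd(w')^{-2}N(w',w)$. The kernel $R$ is dominated, with a constant depending on $D$. For every edge $e=wb$,*

$$
K_a(w,b)S(b,w)=\mathbb P(e)+\frac2\pi\big(\omega_e\,\partial\varphi(w)-\bar\omega_e\,\bar\partial\varphi(w)\big)+O(d(w)^{-2}).\tag{3.4}
$$

*Proof.* Fix $w$, place it at the origin, and write $d=d(w)$ and $\theta=\theta_w$.

*Far zone: distance at least $d/3$ from $w$.* The last term of (3.3) vanishes, and (3.1) gives the bound on $S$. Apply (3.2) with $F=e^{-\varphi(w)}/(\pi z)$, and use $d(w')\le4|w'|$. We obtain

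$$|R(w',w)|\le\frac{Ce^{|\varphi(w')-\varphi(w)|}}{|w'|\,d(w')^2}\le Cd(w')^{-5/2}d^{-1/2}.$$

*Near zone: distance at most $d/3$ from $w$.* We work in the disc $|z|\le d/2$, in the radial gauge $a'=a-d\theta$. Then $K_aS=e^{-i\theta}K_{a'}(e^{i\theta}S)$. Since $\Delta\varphi=O(d^{-2})$, the form $a'$ is $O(|z|/d^2)$, and its first derivatives are $O(d^{-2})$.

From $d\varphi+ia=2\partial\varphi\,dz$ we get

$$
\tilde\phi:=e^{i\theta}\phi_w=\frac1{\pi z}\exp\Big(2z\int_0^1\partial\varphi(tz)\,dt\Big)=\frac1{\pi z}+\psi(z).
$$

The function $\psi$ is smooth, its derivatives of order $\ell\le2$ are $O(d^{-1-\ell})$, and $\psi(0)=\frac2\pi\partial\varphi(w)$. Put $\psi_1=\partial\psi+ia'_z\tilde\phi$. It is $O(d^{-2})$, and its gradient is $O(d^{-2}/|z|)$. Formula (3.3) becomes

$$
e^{i\theta}S=K^{-1}-(1-\zeta)\mathcal E+\big\{\mathsf g(w)(\mathsf f\psi+\mathsf f_1\psi_1)+\text{mirror}\big\}.\tag{3.5}
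$$

This gives the bound on $S$, and also (3.4).

We now apply $K_{a'}$ to (3.5) at a white vertex $w'$. Suppose first that $|w'|$ is bounded. Then $K_{a'}-K$, $K(\mathsf f\psi)$ and $\psi_1$ are all $O(d^{-2})$, so $R(w',w)=O(d^{-2})$.

Suppose next that $|w'|$ exceeds a large constant. We have $KK^{-1}(w',w)=0$. By (3.2) with $\varphi=0$, we have $K\mathcal E=O(|w'|^{-3})$, so $K[(1-\zeta)\mathcal E]=O(d^{-3})$. Write $\Sigma_1,\Sigma_2,\Sigma_3$ for the sums over $b\sim w'$ of $K(w',b)$ multiplied by $z_e\mathsf f(b)$, $\bar z_e\mathsf f(b)$ and $\mathsf f_1(b)$ respectively. Up to errors $O(d^{-2}/|w'|)$, and with all functions evaluated at $w'$,

$$
\begin{aligned}
K(\mathsf f\psi+\mathsf f_1\psi_1)&=\Sigma_1\partial\psi+\Sigma_2\bar\partial\psi+\Sigma_3\psi_1,\\
(K_{a'}-K)(e^{i\theta}S)&=\mathsf g(w)\big(\Sigma_1\,ia'_z\tilde\phi+\Sigma_2\,ia'_{\bar z}\tilde\phi\big)+\text{mirror}.
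\end{aligned}
$$

The total is $\mathsf g(w)$ times

$$(\Sigma_1+\Sigma_3)\psi_1+\Sigma_2(\bar\partial+ia'_{\bar z})\tilde\phi,$$

plus its mirror. The first term vanishes by (2.4), and the second because $\bar\nabla\phi_w=0$. Hence $|R(w',w)|\le Cd^{-2}/(1+|w'|)$ in the near zone.

Finally, if $d>4D$, the disc $|z|\le d/2$ carries no curvature. Then $a'=0$, the function $\psi$ is holomorphic, and $\psi_1=\psi'$. By (3.2) and (3.5), $R(w',w)=O(d^{-3})$ in the near zone. Thus $R$ is dominated. ∎

**Corollary 3.5.** *The matrix $I+R$ is invertible, and $(I+R)^{-1}-I$ is dominated. The inverse has bounded norm on functions that are $O(d^{-5/2})$. The matrix $K_a^{-1}:=S(I+R)^{-1}$ is a right inverse of $K_a$, and*

$$|K_a^{-1}(b,w)-S(b,w)|\le\frac{C\delta}{\sqrt{d(b)d(w)}} .\tag{3.6}$$

*Proof.* Summing over white vertices $y$, we have

$$
\sum_yN(p,y)d(y)^{-5/2}\le\frac{C\delta}{\sqrt{d(p)}},\qquad\sum_yN(p,y)d(y)^{-2}N(y,p')\le\frac{C\delta}{\sqrt{d(p)d(p')}} .
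$$

To see this, expand each factor $N$ into its two terms. If only second terms occur, use $\sum d^{-3}\le C/D$. If one first term occurs, the function $d$ varies by a bounded factor on its support, and the sum gains a factor $1/d$. If two first terms occur, the sum is $O(d^{-2}\log d)$. All the claims now follow from the Neumann series, since $C\delta<1/2$ for large $D$. ∎

### 3.4 The Gaussian formula

Let $\ell_D=\frac1{2\pi}\varphi_D*\Delta\varphi_D$. Then $\ell_D(z)=\log\max(D,|z|)+O(1)$. Moreover $\ell_D(z)=\log|z|$ for $|z|\ge2D$, and $\ell_D(0)=\log D+c_0$ for a constant $c_0$.

**Proposition 3.6.** *For a neutral system,*

$$
\tau(a)=\exp\Big(\frac14\sum_{i,j}q_iq_j\,\ell_D(x_i-x_j)+O(\delta)\Big).
$$

*Proof.* Keep the sites fixed and vary $D$. A dot denotes $D\,\partial_D$. The function $\dot\varphi$ is supported in the discs of radius $D$ around the $x_j$, and its derivatives of order $\ell$ are $O(D^{-\ell})$. In particular, $\dot a$ has finite support. By Lemma 3.1,

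$$
D\,\partial_D\log\tau(a)=\sum_{e=wb}i\dot a(e)\big[K_a(w,b)K_a^{-1}(b,w)-\mathbb P(e)\big].
$$

The sum has $O(D^2)$ terms, and

$$i\dot a(e)=z_e\,\partial\dot\varphi(w)-\bar z_e\,\bar\partial\dot\varphi(w)+O(D^{-2}).$$

Insert (3.4) and (3.6), and sum over each fundamental domain using (2.3). The right-hand side becomes

$$
-\frac2\pi\int\big(\partial\varphi\,\bar\partial\dot\varphi+\bar\partial\varphi\,\partial\dot\varphi\big)+O(\delta)=-\frac1{2\pi}\,D\,\partial_D\int|\operatorname{grad}\varphi|^2+O(\delta).
$$

As $D\to\infty$, the Dirichlet integral tends to $0$ by neutrality. We claim that $\tau(a)\to1$. By neutrality again, $m_a$ is the circulation of a connection of size $O(D^{-2})$ supported on $O(D^2)$ edges, with constants depending on the sites. Edge covariances decay quadratically, by (2.1) and Lemma 2.1(2). So the variance of $\sum m_a(x)h(x)$ is $O(D^{-2}\log D)$, which proves the claim.

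Integrating from $\infty$ down to $D$, the errors add up to $O\big(\int_D^\infty t^{-2}\log t\,dt\big)=O(\delta)$. Finally,

$$-\frac1{2\pi}\int|\operatorname{grad}\varphi|^2=\frac1{2\pi}\int\varphi\,\Delta\varphi=\frac14\sum_{i,j}q_iq_j\,\ell_D(x_i-x_j).\qquad∎$$

## 4 Asymptotics of spin correlations

### 4.1 From smeared vortices to spins

Let $a^\sharp$ be defined as $a$, with $\log|z|$ in place of $\varphi_D$. Its circulation is $\pi q_j$ around the face $x_j$, and zero elsewhere. We have $a^\sharp-a=\sum_jq_jc_{x_j}$, where $c_x$ is supported near $x$ and is covariant under translations. Write $K^\sharp=K_{a^\sharp}$, and set

$$\vartheta(x)=\pi\bar h(x)-\sum_ec_x(e)\mathbb P(e).$$

Then $e^{i\vartheta(x+u)}=\chi(u)e^{i\vartheta(x)}$. By (2.2) and Lemma 3.1,

$$
\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle=e^{i\sum q_j\vartheta(x_j)}\,\tau(a)\,\det\big(I+(K^\sharp-K_a)K_a^{-1}\big).\tag{4.1}
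$$

The kernels $K_aS-I$ and $K^\sharp S-I$ are dominated. By multiplicativity,

$$
\det\big(I+(K^\sharp-K_a)K_a^{-1}\big)=\frac{\det(K^\sharp S)}{\det(K_aS)} .\tag{4.2}
$$

Our first consequence is a lattice analogue of Onsager's electrostatic inequality (see [JSW20]).

**Lemma 4.1.** *For even $n$ and arbitrary sites, set $r_j=\min_{i\ne j}|x_i-x_j|$. Then*

$$|\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle|\le C_n\prod_j(1+r_j)^{-1/4}.$$

*Proof.* Choose $0$-balanced charges, and fix $D$. The determinant in (4.1) has bounded size and bounded entries. By Proposition 3.6 and neutrality,

$$\log|\tau(a)|=-\frac14\int_D^\infty\ \sum_{i,j:\,|x_i-x_j|\le t}q_iq_j\ \frac{dt}t+O(1).$$

At a good scale, as in the proof of Lemma 3.3, the integrand is the sum of the squared charges of the blocks. This is at least the number of indices $j$ with $r_j>t$. ∎

### 4.2 Two states per vortex

Consider a single vortex of charge $+1$ at $x$. Denote its matrices by $K_x$, $K_x^\sharp$ and $S_x$, and set

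$$
\mathsf u_x(b)=e^{-\varphi_D(b-x)/2}\,\overline{\big(\mathsf f(b)-\mathsf f_1(b)\,\partial\varphi_D(b-x)\big)},\qquad\mathsf v_x(w)=e^{-\varphi_D(w-x)/2}\,\mathsf g(w).
$$

Both vectors are $O(d^{-1/2})$. Since $\mathsf u_x$ is the mirror of $L(e^\varphi)$, estimate (3.2) gives $K_x\mathsf u_x=O(d^{-5/2})$. Define four numbers by

$$
\det\big(K_x^\sharp(S_x+t\,\mathsf u_x\mathsf v_x^{T})\big)=\alpha_x+t\gamma_x,\qquad\det\big(K_x(S_x+t\,\mathsf u_x\mathsf v_x^{T})\big)=\alpha^0_x+t\gamma^0_x .
$$

By Corollary 3.5, $\alpha_x^0\ne0$ and

$$\gamma_x^0/\alpha_x^0=\mathsf v_x^T(K_xS_x)^{-1}K_x\mathsf u_x=O(1/D).\tag{4.3}$$

For charge $-1$, all these objects are replaced by their complex conjugates. Finally, put

$$
A_x^D=(De^{c_0})^{1/4}e^{i\vartheta(x)}\frac{\alpha_x}{\alpha_x^0},\qquad B_x^D=(De^{c_0})^{1/4}e^{i\vartheta(x)}\frac{\gamma_x}{\alpha_x^0}.
$$

Translating $x$ by $u$ leaves $\alpha_x$ and $\alpha^0_x$ unchanged. It multiplies both $\mathsf u_x$ and $\mathsf v_x$ by $\overline{\lambda(u)}$, and hence $\gamma_x$ by $\lambda(u)^{-2}$. By Lemma 2.1(4),

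$$
A^D_{x+u}=\chi(u)A_x^D,\qquad B^D_{x+u}=\overline{\chi(u)}\,B_x^D.\tag{4.4}
$$

Now let $\mathbf x=(x_1,\dots,x_n)$ be as in Theorem 1.1, and let $\mathbf q$ be neutral. Set

$$
\mathcal C(\mathbf x)=r^{n/4}\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle,\qquad Z_{\mathbf q}=r^{n/4}\prod_{i<j}|x_i-x_j|^{q_iq_j/2},\qquad s_j=\tfrac12\sum_{i\ne j}q_i\log|x_i-x_j| .
$$

By neutrality, $Z_{\mathbf q}$ is of order one and $s_j=-\frac{q_j}2\log r+O(1)$. Define an $n\times n$ matrix by

$$
Y_{ij}=\frac{e^{s_i-s_j}}{\pi(x_i-x_j)}\ \text{ if }(q_i,q_j)=(-1,+1),\qquad Y_{ij}=\frac{e^{s_j-s_i}}{\pi\,\overline{(x_i-x_j)}}\ \text{ if }(q_i,q_j)=(+1,-1),
$$

and $Y_{ij}=0$ if $q_i=q_j$. Its entries are bounded. The principal minor $\det Y_J$ vanishes unless $\sum_{j\in J}q_j=0$.

In what follows, $O(\delta)$ is uniform in $r$, while $o(1)$ refers to $r\to\infty$ at fixed $D$.

**Proposition 4.2.** *We have $\mathcal C(\mathbf x)=(1+O(\delta))\,\Sigma_{\mathbf q}(\mathbf x)+o(1)$, where*

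$$
\Sigma_{\mathbf q}(\mathbf x)=Z_{\mathbf q}\sum_{J\subset\{1,\dots,n\}}\det Y_J\ \prod_{j\notin J}(A^D_{x_j})^{(q_j)}\prod_{j\in J}(B^D_{x_j})^{(q_j)} .
$$

*Proof.* On bounded neighbourhoods of $x_j$, we have

$$\varphi=\tfrac{q_j}2\varphi_D(\cdot-x_j)+s_j+o(1),$$

and the derivatives of the error also tend to $0$. Let $b$ and $w$ stay within bounded distance of $x_i$ and $x_j$ respectively. Below, the single-vortex objects at $x_j$ are taken with charge $q_j$.

If $i=j$, then (3.3) gives $S(b,w)=S_{x_j}(b,w)+o(1)$.

If $i\ne j$, the term $\mathsf g(w)L\phi_w(b)$ has size $e^{s_i-s_j}/r$. This tends to $0$ unless $(q_i,q_j)=(-1,+1)$. Its mirror tends to $0$ unless $(q_i,q_j)=(+1,-1)$. In every case,

$$S(b,w)=Y_{ij}\,\mathsf u_{x_i}(b)\,\mathsf v_{x_j}(w)+o(1).$$

The kernel $K^\sharp S-I$ is dominated uniformly in $r$. The white vertices at distance more than $\rho$ from all the $x_j$ contribute $O(1/\rho)$ to $\sum d^{-3}$. By Section 2.4, $\det(K^\sharp S)$ therefore equals, up to $o(1)$, the determinant of the block matrix

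$$\Big(\mathbf 1_{i=j}\,K^\sharp_{x_j}S_{x_j}+Y_{ij}\,(K^\sharp_{x_i}\mathsf u_{x_i})\,\mathsf v_{x_j}^T\Big)_{i,j}.$$

This determinant is

$$\sum_J\det Y_J\prod_{j\notin J}\alpha_{x_j}^{(q_j)}\prod_{j\in J}\gamma_{x_j}^{(q_j)}.$$

For invertible diagonal blocks this is the determinant formula for a perturbation of rank $n$, and the general case follows by continuity.

The same argument applies to $K_aS$. Together with (4.3), it gives

$$\det(K_aS)=(1+O(1/D))\prod_j(\alpha^0_{x_j})^{(q_j)}+o(1).$$

Proposition 3.6 gives $r^{n/4}\tau(a)=(De^{c_0})^{n/4}Z_{\mathbf q}\,e^{O(\delta)}$. We conclude by (4.1) and (4.2). ∎

### 4.3 Proof of the asymptotic formula (1.1)

By Lemma 4.1, $\mathcal C$ is bounded. So Proposition 4.2 gives, for every neutral $\mathbf q$,

$$\mathcal C=\Sigma_{\mathbf q}+O(\delta)+o(1).\tag{4.5}$$

We separate the terms of $\Sigma_{\mathbf q}$ by their oscillations. Choose $u_0\in\Lambda$ such that $\chi_0=\chi(u_0)$ is not real. Let $T_j$ be the translation of the $j$-th site by $u_0$, and put

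$$
\Pi_j^{+1}=\frac{T_j-\bar\chi_0}{\chi_0-\bar\chi_0},\qquad\Pi_j^{-1}=\frac{\chi_0-T_j}{\chi_0-\bar\chi_0},\qquad\Pi^{\mathbf p}=\prod_j\Pi_j^{p_j}\quad(\mathbf p\in\{\pm1\}^n).
$$

These operators satisfy $\sum_{\mathbf p}\Pi^{\mathbf p}=I$.

Let $\mathbf q^J$ be the vector $\mathbf q$ with its signs reversed on $J$. The coefficient $Z_{\mathbf q}\det Y_J$ changes by $O(1/r)$ under $T_j$. By (4.4), up to $o(1)$, the operator $\Pi^{\mathbf p}$ keeps the $J$-term of $\Sigma_{\mathbf q}$ if $\mathbf q^J=\mathbf p$, and kills it otherwise. Note that $\mathbf q^J$ is neutral whenever $\det Y_J\neq0$.

If $\mathbf p$ is not neutral, (4.5) therefore gives $\Pi^{\mathbf p}\mathcal C=O(\delta)+o(1)$. If $\mathbf p$ is neutral, we use (4.5) with $\mathbf q=\mathbf p$. Only the term $J=\emptyset$ remains, so

$$
\Pi^{\mathbf p}\mathcal C=Z_{\mathbf p}\prod_j(A^D_{x_j})^{(p_j)}+O(\delta)+o(1).\tag{4.6}
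$$

Summing over $\mathbf p$ gives

$$
\mathcal C=\sum_{\mathbf p\ \mathrm{neutral}}Z_{\mathbf p}\prod_j(A^D_{x_j})^{(p_j)}+O(\delta)+o(1).\tag{4.7}
$$

It remains to let $D\to\infty$. Apply (4.6) with $n=2$ to the sites $x$ and $y+u$, where $x,y\in V_1$ and $u\to\infty$. The left-hand side does not depend on $D$. Hence the matrices $\big(A_x^D\overline{A_y^D}\big)_{x,y\in V_1}$ form a Cauchy family as $D\to\infty$.

Their limit is positive semidefinite and has rank at most one. So it equals $(A_x\overline{A_y})$ for some vector $A$, which we extend to $V$ by $A_{x+u}=\chi(u)A_x$. Each product in (4.7) is a product of entries of these matrices, times a value of $\chi$. Letting $r\to\infty$ and then $D\to\infty$ proves (1.1). ∎

### 4.4 Non-vanishing of the amplitudes

We now assume (N). Place the site $x$ at the origin. Let $\tilde\Gamma$ be the double cover of $\Gamma$ branched at the face $x$, with the lifted Kasteleyn matrix, still denoted by $K$. It is a planar graph. A function on $\tilde\Gamma$ is *odd* if it changes sign when the sheets are exchanged.

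**Lemma 4.3.** *Let $f$ be an odd function on the black vertices of $\tilde\Gamma$. If $Kf=0$ and $f(b)=o(1/|b|)$, then $f=0$. The same holds on white vertices.*

*Proof.* We may assume that $f$ is real. By (N), for all but countably many angles $t$, the real solutions $f_0=\operatorname{Re}(e^{it}\mathsf f)$ and $g_0=\operatorname{Re}(e^{it}\mathsf g)$ vanish nowhere. Fix such an angle.

The flow $g_0(w)K(w,b)f(b)$ is divergence-free and odd. It therefore has an odd stream function $H$ on the faces of $\tilde\Gamma$. The branch face is fixed by the exchange of sheets, so $H(x)=0$. A distant face $y$ is joined to its image on the other sheet by a path of length $O(|y|)$ that stays at distance of order $|y|$ from the origin. Hence $H(y)\to0$ as $y\to\infty$.

Let $H_0$ be a stream function of $g_0Kf_0$. For all but countably many $s$, the function $f+sf_0$ vanishes nowhere. We claim that $H+sH_0$ then has no local extremum at a face $y\ne x$.

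At such an extremum, the flow would circulate around $y$. Since white-to-black orientations alternate along the face, the signs of $g_0K(f+sf_0)$ would alternate along its $2\ell$ edges. Every vertex lies on two of these edges, so the product of the signs of $K$ would be $(-1)^\ell$. This contradicts the Kasteleyn condition.

Thus, on a large finite set of faces, the extrema of $H+sH_0$ are attained at $x$ or on the boundary. Let $s\to0$, and then let the set exhaust $\tilde\Gamma$. We obtain $H=0$, and so $f=0$. ∎

**Lemma 4.4.** *If $A_x=0$, there is a non-zero odd solution of $Kf=0$ on $\tilde\Gamma$ such that, for some $c\in\mathbb C$,*

$$f(b)=c\,\mathsf f(b)\,b^{-1/2}+O(|b|^{-3/2}\log|b|).$$

*Proof.* Fix a large $D$. By (1.1), $\mathcal C(x,x+u)\to0$ as $u\to\infty$. The error in Proposition 4.2 is multiplicative, so $\Sigma_{(+1,-1)}(x,x+u)\to0$ as well. Applying $\Pi^{(+1,-1)}$ gives $A_x^D=0$, that is, $\alpha_x=0$.

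By (4.2) for a single vortex, the determinant of $I+(K_x^\sharp-K_x)K_x^{-1}$ vanishes. This matrix differs from the identity in finitely many rows, so it has a finitely supported null vector $\psi\neq0$. The function $f^\sharp=K_x^{-1}\psi$ satisfies $K_x^\sharp f^\sharp=0$. It is non-zero, since $K_xf^\sharp=\psi$.

By Corollary 3.5, $f^\sharp=S_x\psi'$ with $\psi'=O(d^{-5/2})$. For large $b$ and $|w|\le|b|/2$, formula (3.3) gives

$$S_x(b,w)=\frac{|b|^{1/2}\,\mathsf f(b)}{\pi b}\,\mathsf v_x(w)+O\big(d(w)^{1/2}|b|^{-3/2}\big).$$

The vertices with $|w|>|b|/2$ contribute $O(|b|^{-3/2})$ to $S_x\psi'(b)$, because $|S_x|\le CN$. Summing over $w$ yields

$$f^\sharp(b)=c\,\mathsf f(b)\frac{|b|^{1/2}}{b}+O(|b|^{-3/2}\log|b|),\qquad c=\frac{\mathsf v_x^T\psi'}{\pi}.$$

Finally, $K_x^\sharp(w,b)=K(w,b)e^{\frac i2(\arg b-\arg w)}$. So $f=e^{\frac i2\arg}f^\sharp$ has the required properties. ∎

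*End of the proof of Theorem 1.1.* Suppose that $A_x=0$, and let $f$ and $c$ be given by Lemma 4.4.

By (1.1), the condition $A_x=0$ is equivalent to $\langle\sigma_x\sigma_{x+u}\rangle=o(|u|^{-1/2})$. It is therefore unchanged when the two colours are exchanged. This exchange preserves the complex coordinate defined by (2.3), and swaps $\mathsf f$ with $\mathsf g$ up to a sign. Lemma 4.4 thus also gives a non-zero odd solution of $gK=0$ with

$$g(w)=c'\,\mathsf g(w)\,w^{-1/2}+O(|w|^{-3/2}\log|w|).$$

The product $g(w)K(w,b)f(b)$ is a divergence-free flow on $\Gamma$. Hence, with $\zeta_\rho(z)=\zeta(|z|/\rho)$,

$$\sum_{e=wb}\big(\zeta_\rho(b)-\zeta_\rho(w)\big)\,g(w)K(w,b)f(b)=0 .$$

On the support of this sum, the flow equals $cc'\omega_e/w+O(\rho^{-2}\log\rho)$. By (2.3), as $\rho\to\infty$ the sum tends to

$$cc'\int\frac{\bar\partial\zeta_1}{z}\,d^2z=-\pi cc'.$$

So $c=0$ or $c'=0$. By Lemma 4.3, $f=0$ or $g=0$, which is a contradiction. ∎

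### 4.5 The scaling limit

*Proof of Theorem 1.2.* Odd moments vanish by spin-flip symmetry. For even $n$, write $\mathbb E\prod_j\Phi_r(f_j)^{(q_j)}$ as a Riemann sum in the variables $z_j=x_j/r$.

By Lemma 4.1, the summand is bounded by $C\prod_j\min_{i\ne j}|z_i-z_j|^{-1/4}$, cut off at distance $1/r$. Join each point to its nearest neighbour, breaking ties by a fixed order on pairs. This gives a forest in which each edge is used at most twice. Since $|z|^{-1/2}$ is locally square integrable, the configurations with two points within distance $\kappa$ contribute an amount that tends to $0$ with $\kappa$, uniformly for large $r$.

On the remaining configurations we use (1.1). Consider the term indexed by a neutral vector $\mathbf p$. If $p_j\ne q_j$ for some $j$, it contains the factor $A_{x_j}^2$ or its conjugate. This factor oscillates with the non-trivial character $\chi^{\pm2}$, so the sum over $x_j$ tends to $0$. If $\mathbf p=\mathbf q$, the amplitudes combine into $\prod_j|A_{x_j}|^2$, and the sum converges to the integral in (1.2).

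It remains to check that these moments determine a law. For $m$ positive charges at $z_i$ and $m$ negative charges at $z_i'$, Cauchy's determinant formula gives

$$
\frac{\prod_{i<j}|z_i-z_j|^{1/2}|z_i'-z_j'|^{1/2}}{\prod_{i,j}|z_i-z_j'|^{1/2}}=\Big|\det\frac1{z_i-z_j'}\Big|^{1/2}\le\sum_{\pi\in\mathfrak S_m}\prod_i|z_i-z'_{\pi(i)}|^{-1/2}.
$$

The limit of $\mathbb E|\Phi_r(f)|^{2m}$ is therefore at most $C_f^m\,m!$, and the method of moments applies. ∎

## 5 Examples

### 5.1 The triangular and square lattices

For the triangular lattice, $\Gamma$ is the hexagonal lattice and

$$P=\nu_1+\nu_2e^{ik_1}+\nu_3e^{ik_2}.$$

Condition (L) holds when the three weights satisfy the strict triangle inequalities. Condition (N) is automatic, because the fundamental domain has one vertex of each colour. For equal weights, Theorem 1.1 recovers the form of Stephenson's asymptotics, in every direction.

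For Villain's model, $P=1+e^{ik_1}+e^{ik_2}-e^{i(k_1+k_2)}$. Its zeros are $\pm(\frac\pi2,-\frac\pi2)$, and both conditions hold.

### 5.2 Family III

In the notation of [dTR26], the coupling constants of Family III are given by

$$e^{-2\mathsf J_e}=\frac{k\,|\operatorname{cn}u_e|}{k'+\operatorname{dn}u_e},$$

where $u_e$ is the real part of the rescaled angle difference and $k$ is the elliptic modulus. As $k\to0$, this is equivalent to $\frac k2|\sin\pi(\alpha_T-\alpha_{T'})|$, where $T$ and $T'$ are the two train-tracks crossing $e$.

For the monotone angle maps of [dTR26, Section 5.1], the limiting weights $\nu_e$ are thus Kenyon's critical weights [Ken02] on $G^*$, up to a constant. In Kenyon's complex gauge, constant functions lie in the kernel of the Kasteleyn matrix and of its transpose. Hence $P$ has a zero on the unit torus, with null vectors of constant modulus.

Whenever this zero is not real, both (L) and (N) hold. The zero-temperature point of Family III then has spin exponent $1/2$ and scaling limit $\Phi$. This is the isoradial setting of [Dub11, Dub15].

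### 5.3 Higher genus and tilted ground states

Conditions (L) and (N) are open in the weights. Start from the isotropic triangular lattice with an $\ell\times\ell$ fundamental domain, where $3\nmid\ell$, and perturb all the weights slightly. Both conditions persist, while the spectral curve generically acquires positive genus when $\ell\ge4$.

More generally, consider Fock's weights on a periodic minimal graph, in any genus. The null vectors are then products of theta functions and prime forms, which vanish only on the real locus of the curve [BCdT23]. So (N) follows from (L).

Finally, multiplying $\nu_e$ by $e^{\mathsf B\cdot z_e}$, with $\mathsf B\in\mathbb R^2$, produces the tilted liquid Gibbs measures of the same ground-state model [KOS06]. Theorems 1.1 and 1.2 apply to each of them that satisfies the two conditions. The tilt changes the coordinate, the character and the amplitudes, but not the exponent or the limiting field.

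## References

[BCdT23] C. Boutillier, D. Cimasoni, B. de Tilière. Minimal bipartite dimers and higher genus Harnack curves. *Probab. Math. Phys.* 4 (2023).

[BEV25] E. Basor, T. Ehrhardt, J. A. Virtanen. Asymptotics of block Toeplitz determinants with piecewise continuous symbols. *Comm. Pure Appl. Math.* 78 (2025).

[CHI15] D. Chelkak, C. Hongler, K. Izyurov. Conformal invariance of spin correlations in the planar Ising model. *Ann. of Math.* 181 (2015).

[CLR23] D. Chelkak, B. Laslier, M. Russkikh. Dimer model and holomorphic functions on t-embeddings of planar graphs. *Proc. Lond. Math. Soc.* 126 (2023).

[DIK11] P. Deift, A. Its, I. Krasovsky. Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher–Hartwig singularities. *Ann. of Math.* 174 (2011).

[dTR26] B. de Tilière, L. Rey. Classification of (non)-frustrated 2D Ising models in genus 1 on isoradial graphs. arXiv:2602.13526.

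[Dub11] J. Dubédat. Exact bosonization of the Ising model. arXiv:1112.4399.

[Dub15] J. Dubédat. Dimers and families of Cauchy–Riemann operators I. *J. Amer. Math. Soc.* 28 (2015).

[For80] G. Forgacs. Ground-state correlations and universality in two-dimensional fully frustrated systems. *Phys. Rev. B* 22 (1980).

[JSW20] J. Junnila, E. Saksman, C. Webb. Imaginary multiplicative chaos: moments, regularity and connections to the Ising model. *Ann. Appl. Probab.* 30 (2020).

[Ken02] R. Kenyon. The Laplacian and Dirac operators on critical planar graphs. *Invent. Math.* 150 (2002).

[KOS06] R. Kenyon, A. Okounkov, S. Sheffield. Dimers and amoebae. *Ann. of Math.* 163 (2006).

[KS04] R. Kenyon, S. Sheffield. Dimers, tilings and trees. *J. Combin. Theory Ser. B* 92 (2004).

[NHB84] B. Nienhuis, H. J. Hilhorst, H. W. J. Blöte. Triangular SOS models and cubic-crystal shapes. *J. Phys. A* 17 (1984).

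[Pin04] H. Pinson. Rotational invariance and discrete analyticity in the 2d dimer model. *Comm. Math. Phys.* 245 (2004).

[Ste64] J. Stephenson. Ising-model spin correlations on the triangular lattice. *J. Math. Phys.* 5 (1964).

[Ste70] J. Stephenson. Ising-model spin correlations on the triangular lattice. III. Isotropic antiferromagnetic lattice. *J. Math. Phys.* 11 (1970).

[Vil77] J. Villain. Spin glass with non-random interactions. *J. Phys. C* 10 (1977).

[Wan50] G. H. Wannier. Antiferromagnetism. The triangular Ising net. *Phys. Rev.* 79 (1950).
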